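\documentclass[journal]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\Remark{\vspace*{0.05in}\noindent{\textbf{Remark:} }}
\newcommand\nc{\newcommand}
\nc\ceil[1]{\lceil{#1}\rceil}
\nc\floor[1]{\lfloor{#1}\rfloor}
\nc\ip[1]{\langle{#1}\rangle}
\nc\norm[1]{\|{#1}\|}
\nc\bfe{{\boldsymbol e}}
\nc\bfh{{\boldsymbol h}}
\nc\bfn{{\boldsymbol n}}
\nc\bfv{{\boldsymbol v}}
\nc\bfx{{\boldsymbol x}}
\nc\bfy{{\boldsymbol y}}
\nc\cO{{\mathcal O}}
\nc\cS{{\mathcal S}}
\nc\ff{\mathbb{F}}
\nc\rr{\mathbb{R}}
\nc\qq{\mathbb{Q}}
\nc\cc{\mathbb{C}}
\nc\zz{\mathbb{Z}}

\begin{document}
\title{Double-Error-Correcting Codes of Asymptotically Optimal Redundancy
over Every Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}
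\maketitle

\begin{abstract}
By the Hamming bound, a $q$-ary code of length $n$ that corrects two errors
has at least $(2-o(1))\log_q n$ redundant symbols. Codes attaining this
estimate have long been known for $q\le4$, while for larger alphabets
Dumer's construction gives the coefficient $7/3$. We show that the correct
coefficient is $2$ for every $q$, even if $q$ grows moderately with $n$. We
also lower the coefficient for general alphabets from $3$ to $17/6$ at
distance six, and from $d-3+1/(d-2)$ to $d-3$ at every fixed distance
$d\ge7$. The same methods give, for every $r$, an $r$-uniform hypergraph of
girth at least five with $N$ vertices and $N^{3/2-o(1)}$ edges.
\end{abstract}

\section{Introduction}
How much redundancy is needed to correct a fixed number of errors in a long
word is one of the oldest questions of coding theory. Let $A_q(n,d)$ be the
largest size of a $q$-ary code of length $n$ and minimum distance at least
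$d$, and let
$$
\rho(q,d)\triangleq\limsup_{n\to\infty}\frac{n-\log_qA_q(n,d)}{\log_qn}.
$$
The Hamming bound gives $\rho(q,d)\ge\floor{(d-1)/2}$. For a prime power
$q$, BCH codes give $\rho(q,d)\le\ceil{(d-2)(q-1)/q}$ (see
\cite{mac77,yek04}). These estimates agree for binary codes. For
$q\ge d-1$, however, BCH codes only reach the value $d-2$ of the
Gilbert-Varshamov bound.

The case of two errors, $d=5$, has received particular attention. BCH codes
show that $\rho(2,5)=\rho(3,5)=2$, and the codes of Dumer and Zinoviev
\cite{dum78} show that $\rho(4,5)=2$. For general $q$, Dumer
\cite{dum88,dum95} proved that $\rho(q,5)\le7/3$ and $\rho(q,6)\le3$.
Yekhanin and Dumer \cite{yek04} later obtained
$\rho(q,d)\le d-3+1/(d-2)$ for every distance, and their paper surveys the
sharper results available for particular small parameters. These are the
best general bounds for $d\ge5$ that are known to us. They leave
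$\rho(q,5)$ undetermined for every $q\ge5$.

In this work we prove that $\rho(q,5)=2$ for all $q$. We start from the
approach of Chee, Kiah and Purkayastha \cite{che13} to symbol weight codes.
They split a space into constant composition spaces, separate the pieces by
a metric on compositions, and find large codes by averaging over the cosets
of a Reed-Solomon code. We apply this approach to the whole Hamming space.
Its benefit here is that the differences between two words of the same
composition form directed cycles on the alphabet. We label the symbols by
algebraic integers so that each short cycle is monotone in some real
embedding. The sphere construction of Behrend \cite{beh46} then excludes
a single cycle, and one quadratic check excludes a pair of cycles.

The combination of a quadratic check with Behrend's construction is due to
Ruzsa \cite{ruz93}, who used it for individual linear equations in four
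variables. Haymaker, Tait and Timmons \cite{hay24} explained why it does not
readily extend to many equations at once, and they related this difficulty
to codes of distance five. Our use of number fields overcomes it.

The following section fixes the notation. Section~\ref{sec:five} determines
the asymptotic redundancy at distance five, with an error term that is
uniform in $q$. In Section~\ref{sec:fixed} we give a second construction,
for fixed $q$, which shows that $\rho(q,d)\le d-3$ for $d\ge4$ and that
$\rho(q,6)\le17/6$. In Section~\ref{sec:applications} we use it to determine
the growth exponents of $k$-fold Sidon sets and of uniform hypergraphs of
girth five.

\section{Preliminaries}
We take $\zz_q=\{0,\dots,q-1\}$ as the alphabet, with no assumption that $q$
is a prime power. In all calculations its symbols are treated as ordinary
integers. We write $d_H$ for the Hamming distance.

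Let $\chi_q(n,d)$ be the least number of codes of minimum distance at least
$d$ into which $\zz_q^n$ can be partitioned. Averaging over the parts, as is
done over cosets in \cite{che13}, shows that every set
$\cS\subseteq\zz_q^n$ contains such a code with at least
$|\cS|/\chi_q(n,d)$ words. In particular,
\begin{equation}
\label{eq:average}
A_q(n,d)\ge q^n/\chi_q(n,d).
\end{equation}

The \emph{composition} of a word is the vector $\bfn=[n_0,\dots,n_{q-1}]$,
where $n_a$ counts the occurrences of the symbol $a$. The metric on
compositions introduced in \cite{che13} is
$$
d_+(\bfn,\bfn')\triangleq\sum_a\max\{n_a-n'_a,0\}.
$$
A substitution moves the composition by one in this metric. Hence words
$\bfx,\bfy$ with compositions $\bfn,\bfn'$ satisfy
$d_+(\bfn,\bfn')\le d_H(\bfx,\bfy)$. Power sums, used as in Graham and
Sloane \cite{gra80}, separate nearby compositions at a cost that does not
depend on $n$.

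\begin{lemma}
\label{lem:composition}
There is a function $S_0$ on $\zz_q^n$, taking at most $(4q)^4$ values, such
that any two words with $S_0(\bfx)=S_0(\bfy)$ and $d_H(\bfx,\bfy)\le4$ have
the same composition.
\end{lemma}
\begin{IEEEproof}
Choose a prime $\ell$ with $2q<\ell\le4q$. Let $S_0$ consist of the sums
$\sum_an_aa^j$ modulo $\ell$, for $j=1,2,3,4$. If $\bfx,\bfy$ are as in the
statement, then the positive and negative parts of $\bfn-\bfn'$ define two
disjoint multisets in $\ff_\ell$. Both have size $d_+(\bfn,\bfn')\le4$, and
their first four power sums agree. Since $\ell>4$, Newton's identities show
that the multisets are equal. Thus they are empty.
\end{IEEEproof}

Suppose that $\bfx$ and $\bfy$ have the same composition. For each position
$i$ with $x_i\ne y_i$, draw an arc from $y_i$ to $x_i$. We obtain a loopless
directed multigraph on $\zz_q$ in which each vertex has equal indegree and
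outdegree. Its arcs can therefore be partitioned into directed cycles without
repeated vertices. If $0<d_H(\bfx,\bfy)\le4$, then one of the following
holds:
\begin{enumerate}
\item[(A)] the arcs form one cycle, of length $2$, $3$ or $4$;
\item[(B)] the arcs form two cycles of length $2$.
\end{enumerate}

We attach a label $\lambda_a$ to each symbol $a$ and a vector $\bfh_i$ to
each position $i$, and we use the check $\sum_i\lambda_{x_i}\bfh_i$. The
next example indicates why the labels are taken from a number field.

\begin{example}
Let $q=4$ and $\lambda_a=a$. The check misses the cycle $0\to1\to2\to3\to0$
only if the corresponding vectors satisfy $\bfh_1+\bfh_2+\bfh_3=3\bfh_4$.
Distinct points of a sphere cannot do so. The cycle $0\to2\to1\to3\to0$
gives $2\bfh_1-\bfh_2+2\bfh_3=3\bfh_4$, to which convexity does not apply.
Now use the labels $0,\,3-\sqrt2,\,3+\sqrt2,\,6$ instead. The first cycle
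still gives a convex combination. The second gives
$$
(3+\sqrt2)\bfh_1-2\sqrt2\,\bfh_2+(3+\sqrt2)\bfh_3=6\bfh_4,
$$
which turns into a convex combination under $\sqrt2\mapsto-\sqrt2$.
\end{example}

\section{Asymptotic size of double-error-correcting codes}
\label{sec:five}
Our main result is the following theorem. All implied constants in this
section are absolute.

\begin{theorem}
\label{thm:five}
There is an absolute constant $C$ with the following property. Let $q\ge3$,
put $\Lambda=\ln q\cdot\ln\ln q$, and suppose that $\ln n\ge\Lambda$. Then
$$
\chi_q(n,5)\le n^2e^{C\sqrt{\Lambda\ln n}},
$$
and
$$
\frac{q^n}{n^2}\,e^{-C\sqrt{\Lambda\ln n}}\le A_q(n,5)
\le\frac{q^n}{\binom n2}.
$$
In particular, $\rho(q,5)=2$ for every $q\ge3$.
\end{theorem}

The proof rests on three lemmas. Lemma~\ref{lem:labels} provides the labels
of the symbols and Lemma~\ref{lem:sphere} provides the vectors for the
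positions. Lemma~\ref{lem:cycle} shows that together they exclude case (A).
Case (B) is excluded by a further check, which we define in the proof of the
theorem.

Let $D$ be the least power of two with $D\ge1024\ln q$, and let $\zeta$ be
a primitive root of unity of order $4D$. We need the following standard
facts (see \cite[Chapter~2]{was97}). The field $\qq(\zeta+\zeta^{-1})$ has
degree $D$, and its embeddings $\sigma_1,\dots,\sigma_D$ are all real. Its
ring of integers $\cO$ has the $\zz$-basis
\begin{equation}
\label{eq:basis}
1,\qquad\zeta^j+\zeta^{-j}\quad(1\le j<D),
\end{equation}
which $(\sigma_1,\dots,\sigma_D)$ maps to a basis of $\rr^D$. A prime
$p\equiv3\pmod8$ generates the Galois group $(\zz/4D\zz)^*/\{\pm1\}$, so
$\cO/p\cO$ is a field with $p^D$ elements.

For $x\in\cO$ put $\norm x=\max_j|\sigma_j(x)|$. The elements
\eqref{eq:basis} satisfy $\norm x\le2$. Every nonzero $x\in\cO$ satisfies
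$\norm x\ge1$, because $\prod_j\sigma_j(x)$ is a nonzero integer. It follows
that
\begin{equation}
\label{eq:lift}
x\in p\cO\ \text{ and }\ \norm x<p\quad\Longrightarrow\quad x=0.
\end{equation}

\begin{lemma}
\label{lem:labels}
There exist $\lambda_0,\dots,\lambda_{q-1}\in\cO$ with
$\norm{\lambda_a}\le10D$ such that, for every sequence $a_1,\dots,a_k$ of
distinct symbols with $2\le k\le4$, some embedding $\sigma_j$ satisfies
$$
\sigma_j(\lambda_{a_1})<\dots<\sigma_j(\lambda_{a_k}).
$$
Consequently the labels are distinct, and different two-element sets
$\{a,b\}$ have different sums $\lambda_a+\lambda_b$.
\end{lemma}
\begin{IEEEproof}
Choose $t_{a,j}\in\{0,1,2,3\}$ uniformly and independently, for $a\in\zz_q$
and $1\le j\le D$. Say that $j$ \emph{serves} the sequence $a_1,\dots,a_k$
if $t_{a_i,j}=i-1$ for all $i$. This has probability at least $1/256$.
A given sequence is therefore left unserved with probability at most
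$e^{-D/256}\le q^{-4}$. There are fewer than $q^4$ sequences, so we can fix
a choice in which all of them are served.

For each $a$, expand the vector $(3Dt_{a,j})_{j=1}^D$ in the image of the
basis \eqref{eq:basis}, and round each coefficient to a nearest integer.
This gives $\lambda_a\in\cO$ with
$$
|\sigma_j(\lambda_a)-3Dt_{a,j}|\le D\quad\text{for all }j.
$$
Hence $\norm{\lambda_a}\le10D$, and an index that serves a sequence puts its
labels in increasing order.

Taking $k=2$ shows that the labels are distinct, so two different pairs with
a common symbol have different sums. For two disjoint pairs, use an
embedding in which both labels of the first pair lie below both labels of
the second.
\end{IEEEproof}

\begin{lemma}
\label{lem:sphere}
For positive integers $s$ and $M$ there is a set $H\subseteq\cO^s$ with
$$
|H|\ge\left(\frac{M^{s-2}}{5sD^2}\right)^D,
$$
such that every entry $x$ of a vector in $H$ satisfies $\norm x\le2DM$, and
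the sum of the squares of the entries is the same element of $\cO$ for all
vectors in $H$.
\end{lemma}
\begin{IEEEproof}
Consider the $M^{Ds}$ vectors whose entries have all their coefficients,
with respect to \eqref{eq:basis}, in $\{0,\dots,M-1\}$. These entries
satisfy $\norm x\le2DM$. The map $(\sigma_1,\dots,\sigma_D)$ sends the sum
of squares of such a vector into $[0,4sD^2M^2]^D$. Distinct elements of
$\cO$ differ by at least one in some embedding, so each half-open unit cube
contains at most one image. Thus the sum of squares takes at most
$(5sD^2M^2)^D$ values. Let $H$ consist of the vectors with a most frequent
value.
\end{IEEEproof}

\begin{lemma}
\label{lem:cycle}
Let $a_1,\dots,a_k$ be distinct symbols, where $2\le k\le4$, and put
$a_{k+1}=a_1$. If $\bfh_1,\dots,\bfh_k\in H$ satisfy
\begin{equation}
\label{eq:cycle}
\sum_{i=1}^k(\lambda_{a_{i+1}}-\lambda_{a_i})\bfh_i=\mathbf0,
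\end{equation}
then $\bfh_1=\dots=\bfh_k$.
\end{lemma}
\begin{IEEEproof}
Take the embedding $\sigma_j$ given by Lemma~\ref{lem:labels}, and put
$\bfv_i=\sigma_j(\bfh_i)\in\rr^s$. By Lemma~\ref{lem:sphere} these vectors
have the same Euclidean length. The numbers
$c_i=\sigma_j(\lambda_{a_{i+1}}-\lambda_{a_i})$ have sum zero, and $c_i>0$
for $i<k$. Equation \eqref{eq:cycle} gives
$\sum_{i<k}c_i(\bfv_i-\bfv_k)=\mathbf0$. Therefore
$$
\sum_{i<k}c_i|\bfv_i-\bfv_k|^2
=-2\,\bfv_k\cdot\sum_{i<k}c_i(\bfv_i-\bfv_k)=0.
$$
So all the $\bfv_i$ are equal. Since $\sigma_j$ is injective, all the
$\bfh_i$ are equal.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:five}]
Set
$$
s=4+\left\lceil\sqrt{(\ln n)/\Lambda}\,\right\rceil,\qquad
M=\left\lceil(5sD^2n^{1/D})^{1/(s-2)}\right\rceil.
$$
The set $H$ of Lemma~\ref{lem:sphere} then contains $n$ distinct vectors
$\bfh_1,\dots,\bfh_n$. Let $p$ be the least prime with $p\equiv3\pmod8$ and
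$p>160D^2M$. By the prime number theorem for arithmetic progressions,
$p=O(D^2M)$.

Let $F$ be an extension of degree $s+1$ of the field $\cO/p\cO$, with basis
$\omega_1,\dots,\omega_s,\gamma$. Let $V$ be the span of
$\omega_1,\dots,\omega_s$, and let $u_i\in V$ be the element whose
coordinate vector is $\bfh_i$ modulo $p$. We keep the notation $\lambda_a$
for the residues of the labels. By \eqref{eq:lift} the $u_i$ are distinct,
and the two distinctness assertions of Lemma~\ref{lem:labels} remain true
modulo $p$. Define
\begin{align*}
S_1(\bfx)&=\sum_{i=1}^n\lambda_{x_i}u_i\in V,\\
S_2(\bfx)&=\sum_{i=1}^n
 \left(\lambda_{x_i}u_i^2+\gamma\lambda_{x_i}^2u_i\right)\in F,
\end{align*}
and partition $\zz_q^n$ according to the value of $(S_0,S_1,S_2)$.

Suppose that $\bfx$ and $\bfy$ lie in the same part and that
$0<d_H(\bfx,\bfy)\le4$. By Lemma~\ref{lem:composition} they have the same
composition, so case (A) or case (B) holds.

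In case (A), the equality $S_1(\bfx)=S_1(\bfy)$ says that an equation of the
form \eqref{eq:cycle} holds modulo $p$, with distinct vectors of $H$. Each
entry $x$ of its left side satisfies
$\norm x\le4\cdot20D\cdot2DM<p$. By \eqref{eq:lift} the equation holds in
$\cO^s$, which contradicts Lemma~\ref{lem:cycle}.

In case (B), there are four distinct positions $i,j,i',j'$ and symbols
$a\ne b$, $a'\ne b'$ such that
\begin{align*}
x_i=y_j&=a,& x_j=y_i&=b,\\
x_{i'}=y_{j'}&=a',& x_{j'}=y_{i'}&=b'.
\end{align*}
Put
$$
T=(\lambda_a-\lambda_b)(u_i-u_j),\quad
R=u_i+u_j+\gamma(\lambda_a+\lambda_b),
$$
and define $T',R'$ in the same way from the primed data. Then
\begin{align*}
0&=S_1(\bfx)-S_1(\bfy)=T+T',\\
0&=S_2(\bfx)-S_2(\bfy)=TR+T'R'.
\end{align*}
Since $T\ne0$, we get $R=R'$. Comparing the coefficients of $\gamma$ gives
$\lambda_a+\lambda_b=\lambda_{a'}+\lambda_{b'}$, and hence
$\{a,b\}=\{a',b'\}$. Exchanging $(i',a')$ with $(j',b')$ leaves $T'$ and
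$R'$ unchanged, so we may assume that $a'=a$ and $b'=b$. The equations
$T=-T'$ and $R=R'$ now read
$$
u_i-u_j=u_{j'}-u_{i'},\qquad u_i+u_j=u_{i'}+u_{j'}.
$$
As $p$ is odd, $u_i=u_{j'}$, a contradiction. Thus every part has minimum
distance at least five.

It remains to count the parts. Since $s\ge5$, we have
$(5sD^2)^{1/(s-2)}\le3D$, and so $p=O(D^3n^{1/(D(s-2))})$. There are at most
$(4q)^4p^{D(2s+1)}$ parts, and $D\ln D=O(\Lambda)$. Hence
\begin{align*}
\ln\chi_q(n,5)&\le\frac{2s+1}{s-2}\ln n+O(sD\ln D)\\
&=2\ln n+O\left(\frac{\ln n}s+s\Lambda\right)\\
&=2\ln n+O\left(\sqrt{\Lambda\ln n}\right),
\end{align*}
where the last step uses $\Lambda\le\ln n$. The lower bound on $A_q(n,5)$
follows from \eqref{eq:average}, and the upper bound from the Hamming bound.
\end{IEEEproof}

\Remark
The optimal redundancy is thus $(2+o(1))\log_qn$ whenever
$\ln q\cdot\ln\ln q=o(\ln n)$. In this range every constant composition
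space, and every symbol weight space in the sense of \cite{che13}, contains
a code of distance five that occupies a fraction at least $n^{-2-o(1)}$ of
the space.

\section{Lower bounds on codes of fixed distance}
\label{sec:fixed}
We now fix both $q$ and $d$. From here on, implied constants may depend on
all the parameters that are declared to be fixed.

\begin{theorem}
\label{thm:fixed}
For fixed $q\ge2$ and $d\ge4$,
\begin{align*}
\chi_q(n,d)&\le n^{d-3}e^{O(\sqrt{\ln n})},\\
\chi_q(n,6)&\le n^{17/6}e^{O(\sqrt{\ln n})}.
\end{align*}
Hence $\rho(q,d)\le d-3$ and $\rho(q,6)\le17/6$.
\end{theorem}

The case $d=4$ needs only Behrend's construction, and we do not claim it as
new. The case $d=5$ gives a second proof that $\rho(q,5)=2$, without
uniformity in $q$.

We deduce the theorem from a statement about integers. Call a sequence
$g_1,\dots,g_n$ in an abelian group \emph{$(w,B)$-free} if
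$\sum_ie_ig_i\ne0$ for every nonzero $\bfe\in\zz^n$ that has at most $w$
nonzero entries and satisfies $\sum_ie_i=0$ and $|e_i|\le B$ for all $i$.
For $w\ge2$ and $B\ge1$ the terms of such a sequence are distinct.

\begin{proposition}
\label{prop:free}
Fix integers $w\ge3$ and $B\ge1$. For all large $n$ there is
a $(w,B)$-free sequence of $n$ integers in $[0,N]$, where
$N\le n^{w-2}e^{O(\sqrt{\ln n})}$. For $w=5$ the exponent $w-2$ can be
replaced by $17/6$.
\end{proposition}

The idea is to use Reed-Solomon checks of degrees up to $w-2$, one fewer
than the Vandermonde argument requires. Lemma~\ref{lem:ratios} shows that
the position sets which escape these checks have a bounded number of
possible ratios. Lemma~\ref{lem:avoid} chooses the finite field so that all
these ratios are residues of \emph{real} algebraic numbers, and then avoids
them by means of a sphere.

\subsection{Sets avoiding algebraic ratios}

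\begin{lemma}
\label{lem:ratios}
For integers $w\ge3$ and $B\ge1$ there is a nonzero polynomial $P\in\zz[T]$
with the following property. Let $z_1,\dots,z_k$, where $2\le k\le w$, be
distinct elements of a field of characteristic $p>B$. Let $e_1,\dots,e_k$ be
nonzero integers with $|e_i|\le B$ and $\sum_ie_i=0$. If
\begin{equation}
\label{eq:moments}
\sum_{i=1}^ke_iz_i^j=0\qquad(1\le j\le w-2),
\end{equation}
then $k=w$ and $P\big((z_3-z_1)/(z_2-z_1)\big)=0$.
\end{lemma}
\begin{IEEEproof}
Equation \eqref{eq:moments} also holds for $j=0$. If $k<w$, the equations
for $0\le j<k$ form a nonsingular Vandermonde system. This is impossible,
since the $e_i$ are nonzero modulo $p$. So $k=w$. The equations for
$0\le j\le w-2$ are preserved by affine substitutions, so we may assume that
$z_1=0$ and $z_2=1$.

Fix $\bfe$, put $Z_1=0$ and $Z_2=1$, and consider the polynomials
$$
f_j=\sum_{i=1}^we_iZ_i^j\quad(1\le j\le w-2),\qquad
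\Delta=\prod_{i<l}(Z_l-Z_i)
$$
in $\zz[Z_3,\dots,Z_w]$. The Jacobian determinant of $f_1,\dots,f_{w-2}$ is
$$
(w-2)!\,\prod_{i=3}^we_i\prod_{3\le i<l\le w}(Z_l-Z_i).
$$
Thus every common complex zero of the $f_j$ with $\Delta\ne0$ is isolated.
An algebraic set has finitely many isolated points, so there are finitely
many such zeros. They are permuted by the automorphisms of $\cc$, and hence
their coordinates are algebraic. Choose a nonzero $Q\in\zz[T]$ that vanishes
at the $Z_3$-coordinate of each of them.

Now $Q(Z_3)\Delta$ vanishes at all common complex zeros of the $f_j$. By
Hilbert's Nullstellensatz, some power $(Q(Z_3)\Delta)^t$ lies in the ideal
that they generate over $\qq$. Clearing denominators, we find a positive
integer $c$ such that $c\,Q(Z_3)^t\Delta^t$ lies in the ideal that they
generate in $\zz[Z_3,\dots,Z_w]$. This identity can be evaluated in any
field. It shows that $P_{\bfe}=cQ^t$ vanishes at $z_3$. Let $P$ be the
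product of the $P_{\bfe}$ over the finitely many admissible vectors $\bfe$
of length $w$.
\end{IEEEproof}

The next proof uses the Chebotarev density theorem in the following form
(see \cite{lag77}). Let $L/\qq$ be a finite Galois extension and let $\tau$
be an automorphism of $L$. Then the unramified primes $p$ for which $\tau$
is the Frobenius automorphism of some prime of $L$ above $p$ have positive
natural density among the primes. In particular, the interval $(X,2X]$
contains such a prime for all large $X$.

\begin{lemma}
\label{lem:avoid}
Fix a nonzero $P\in\zz[T]$ and an integer $B$. Let $n$ be large, and let $s$
be an integer with $\sqrt{\ln n}\le s\le2\sqrt{\ln n}$. There exist a prime
$p>B$ with $p^s\le ne^{O(\sqrt{\ln n})}$ and a set $H\subseteq\ff_{p^s}$ of
size $n$ with the following property. If $h_1,h_2,h_3\in H$ are distinct and
$z=(h_3-h_1)/(h_2-h_1)$ lies in a subfield of odd degree over $\ff_p$, then
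$P(z)\ne0$.
\end{lemma}
\begin{IEEEproof}
Write $P(T)=c\prod_{l=1}^\nu(T-\theta_l)$. Let $L\subset\cc$ be the
splitting field of $(T^2+1)P(T)$, and put $K=L\cap\rr$. In this proof, $D$
denotes the degree of $K$ and $\cO\subset\rr$ its ring of integers. The real
and imaginary parts of each $\theta_l$ lie in $K$. So there is a positive
integer $m$ with $m\theta_l=\alpha_l+\beta_l\sqrt{-1}$ and
$\alpha_l,\beta_l\in\cO$ for all $l$. Multiplying $P$ by its complex
conjugate gives the identity
\begin{equation}
\label{eq:squares}
m^{2\nu}P(T)^2=c^2\prod_{l=1}^\nu\left((mT-\alpha_l)^2+\beta_l^2\right)
\end{equation}
in $\cO[T]$.

Fix a $\zz$-basis of $\cO$, and let $X_M$ be the set of the $M^D$ elements
with coefficients in $\{0,\dots,M-1\}$. There is a constant $C_1\ge1$ such
that, for all $x_1,x_2,x_3\in X_M$ and all $l$, every conjugate of
\begin{equation}
\label{eq:small}
x_2-x_1\quad\text{and of}\quad m(x_3-x_1)-\alpha_l(x_2-x_1)
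\end{equation}
has modulus at most $C_1M$. The sum of the squares of the entries of
a vector in $X_M^s$ has coefficients of size $O(sM^2)$. It therefore takes
at most $(C_2sM^2)^D$ values, for a constant $C_2\ge1$. Put
$$
M=\left\lceil(C_2sn^{1/D})^{1/(s-2)}\right\rceil.
$$
Then some set $Y\subseteq X_M^s$ of $n$ vectors has a constant sum of
squares. This set lies on a sphere in $\rr^s$, so no three of its points
are collinear.

Note that $M\to\infty$ as $n\to\infty$. Apply the Chebotarev density theorem
with $\tau$ equal to complex conjugation, and take a corresponding prime
with
$$
(C_1M)^D<p\le2(C_1M)^D.
$$
For large $n$ we have $p>\max\{2,B,|c|\}$, and
$$
p^s\le e^{O(s)}n^{s/(s-2)}=ne^{O(\sqrt{\ln n})}.
$$
Modulo a suitable prime of $L$ above $p$, every algebraic integer $x\in L$
satisfies $x^p\equiv\bar x$. Taking $x=\sqrt{-1}$ shows that
$p\equiv3\pmod4$. Taking $x\in\cO$ shows that reduction defines a ring
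homomorphism $\varphi:\cO\to\ff_p$. The norm of a nonzero element of its
kernel is a nonzero multiple of $p$. The elements \eqref{eq:small} have
norms of absolute value less than $p$, so they lie in the kernel only if
they are zero.

Identify $\ff_{p^s}$ with $\ff_p^s$ by means of a basis, and let $H$ be the
image of $Y$ under $\varphi$, applied entrywise. By the previous paragraph,
$|H|=n$. Suppose that $h_1,h_2,h_3,z$ are as in the statement and that
$P(z)=0$. By \eqref{eq:squares}, for some $l$ we have
$$
(mz-\varphi(\alpha_l))^2+\varphi(\beta_l)^2=0.
$$
Since $p\equiv3\pmod4$, the element $-1$ is not a square in an extension of
$\ff_p$ of odd degree. Hence $mz=\varphi(\alpha_l)$, that is,
$$
m(h_3-h_1)=\varphi(\alpha_l)(h_2-h_1).
$$
This relation has coefficients in $\ff_p$, so it holds in each of the $s$
coordinates. Let $\bfy_i\in Y$ be the preimage of $h_i$. Every entry of
$m(\bfy_3-\bfy_1)-\alpha_l(\bfy_2-\bfy_1)$ has the form \eqref{eq:small} and
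lies in the kernel of $\varphi$, and so it is zero. Since $\alpha_l$ is
real, $\bfy_1,\bfy_2,\bfy_3$ are collinear in $\rr^s$, a contradiction.
\end{IEEEproof}

\subsection{Construction of the codes}
For $w=5$ we supplement the two lemmas by quadratic checks, which force the
error positions onto a line, and by a norm. Checks of these kinds were used
by Dumer \cite{dum88,dum95} and by Yekhanin and Dumer \cite{yek04}.

\begin{IEEEproof}[Proof of Proposition~\ref{prop:free}]
Take $P$ from Lemma~\ref{lem:ratios}. We first find a $(w,B)$-free sequence
in a vector space over $\ff_p$.

Apply Lemma~\ref{lem:avoid} with $s$ odd, and consider the vectors
$$
g(h)=(h,h^2,\dots,h^{w-2}),\qquad h\in H.
$$
By Lemma~\ref{lem:ratios}, a forbidden relation among them would give three
distinct elements of $H$ whose ratio is a root of $P$. This ratio lies in
$\ff_{p^s}$, which has odd degree, contrary to Lemma~\ref{lem:avoid}. So the
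vectors form a $(w,B)$-free sequence in a space of dimension $(w-2)s$.

For $w=5$, apply Lemma~\ref{lem:avoid} instead with $s$ divisible by six.
Put $t=s/2$ and
$$
g(h)=\left(h,\ h^{1+p^t},\ h^{1+p^{t+1}},\ h^{1+p^{s/3}+p^{2s/3}}\right).
$$
The second and fourth components lie in $\ff_{p^{s/2}}$ and $\ff_{p^{s/3}}$,
respectively. Hence $g$ takes values in a space of dimension
$s+s/2+s+s/3=17s/6$. Suppose that $\sum_{i=1}^ke_ig(h_i)=0$ is a forbidden
relation, with $2\le k\le5$, distinct $h_i\in H$ and nonzero $e_i$.

Equip $\ff_{p^s}^k$ with the nondegenerate symmetric form
$\ip{\bfx,\bfy}=\sum_ie_ix_iy_i$. Let $\bfv_j=(h_1^{p^j},\dots,h_k^{p^j})$,
with $j$ read modulo $s$, and let $\mathbf1$ be the all-one vector. We have
$\ip{\mathbf1,\mathbf1}=0$. Raising the first three components of the
relation to powers of $p$ gives $\ip{\mathbf1,\bfv_j}=0$ for all $j$, and
$\ip{\bfv_a,\bfv_b}=0$ when $b-a\equiv t$ or $t+1$. By symmetry the latter
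also holds when $b-a\equiv-(t+1)\equiv t-1$. Therefore the spaces
$$
\operatorname{span}\{\mathbf1,\bfv_0,\bfv_1\}\quad\text{and}\quad
\operatorname{span}\{\mathbf1,\bfv_t,\bfv_{t+1}\}
$$
are orthogonal. The second is the image of the first under a field
automorphism, so they have the same dimension. This dimension is at most
$k/2<3$.

As $\mathbf1$ and $\bfv_0$ are independent, $\bfv_1$ is a linear combination
of them. Thus the map $h\mapsto h^p$ agrees with an affine map on
$h_1,\dots,h_k$. It follows that the ratios $z_i=(h_i-h_1)/(h_2-h_1)$
satisfy $z_i^p=z_i$, and so they lie in $\ff_p$. For $z\in\ff_p$, the first,
second and fourth components of $g(h_1+z(h_2-h_1))$ are polynomials in $z$
of degrees exactly one, two and three. The relation therefore gives
$\sum_ie_iz_i^j=0$ for $j=1,2,3$ in turn. By Lemma~\ref{lem:ratios}, $k=5$
and $P(z_3)=0$. Since $z_3\in\ff_p$, this contradicts
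Lemma~\ref{lem:avoid}.

In both cases we have a $(w,B)$-free sequence of length $n$ in
$\ff_p^{\kappa s}$, where $\kappa=w-2$ or $\kappa=17/6$. Represent the
coordinates of each vector by $0,\dots,p-1$, and read them as the digits of
an integer in base $wBp$. In a forbidden relation among these integers, the
combination of the digits at any one place has absolute value less than the
base. Working upward from the lowest place, we see that all these
combinations vanish. This gives a forbidden relation among the vectors.
Hence the integers are $(w,B)$-free, and they are less than
$(wBp)^{\kappa s}\le n^\kappa e^{O(\sqrt{\ln n})}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:fixed}]
Let $w=d-1$ and $B=q-1$, and take $g_1,\dots,g_n\in[0,N]$ from
Proposition~\ref{prop:free}. In the manner of Varshamov and Tenengolts
\cite{var65}, partition $\zz_q^n$ according to
$$
\sum_ix_i\bmod(wB+1)\quad\text{and}\quad\sum_ix_ig_i\bmod(wBN+1).
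$$
Let $\bfx,\bfy$ lie in one part, with $d_H(\bfx,\bfy)\le w$, and put
$\bfe=\bfx-\bfy\in\zz^n$. Since $|\sum_ie_i|\le wB$ and
$|\sum_ie_ig_i|\le wBN$, both sums vanish. Hence $\bfe=\mathbf0$. There are
$O(N)$ parts, and the bounds on $\rho$ follow from \eqref{eq:average}.
\end{IEEEproof}

\section{Constructions of Sidon sets and hypergraphs}
\label{sec:applications}
Proposition~\ref{prop:free} also determines the exponents in two extremal
problems studied by Lazebnik and Verstra\"ete \cite{laz03}.

A solution of $\sum_ic_ix_i=0$ is \emph{trivial} if, for each value, the
coefficients of the variables taking that value have sum zero. A set of
integers is a \emph{$k$-fold Sidon set} if it contains only trivial
solutions of every equation $\sum_{i=1}^4c_ix_i=0$ with integer coefficients
satisfying $|c_i|\le k$ and $\sum_ic_i=0$.

A \emph{cycle} of length $l\ge2$ in a hypergraph consists of distinct
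vertices $v_1,\dots,v_l$ and distinct edges $E_1,\dots,E_l$ with
$v_i,v_{i+1}\in E_i$, the indices being read modulo $l$. The \emph{girth} is
the least length of a cycle. For $3$-uniform hypergraphs on $N$ vertices
with girth at least five, the largest number of edges is
$(1/6+o(1))N^{3/2}$ \cite{laz03}. A lower bound of $N^{3/2-o(1)}$ for every
uniformity $r$ was asserted without proof in \cite{tim15}. Haymaker, Tait
and Timmons \cite{hay24} identified an obstacle to the intended argument,
and they proved the bound for $r\in\{4,5,6\}$. The second part of the next
theorem proves it for all $r$.

\begin{theorem}
\label{thm:applications}
Fix $k\ge1$ and $r\ge2$.
\begin{enumerate}
\item The largest $k$-fold Sidon set in $\{0,\dots,N\}$ has size between
$N^{1/2}e^{-O(\sqrt{\ln N})}$ and $O(N^{1/2})$.
\item The largest number of edges in an $r$-uniform hypergraph on $N$
vertices with girth at least five lies between
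$N^{3/2}e^{-O(\sqrt{\ln N})}$ and $O(N^{3/2})$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
For any fixed $B$, Proposition~\ref{prop:free} with $w=4$ gives
a $(4,B)$-free set $A\subseteq\{0,\dots,N\}$ with
$|A|\ge N^{1/2}e^{-O(\sqrt{\ln N})}$.

For the first part take $B=4k$. Collecting equal terms in a nontrivial
solution would give a forbidden relation, so $A$ is a $k$-fold Sidon set.
The upper bound holds because the positive differences in any such set are
distinct.

For the second part take $B=2^{r+2}$. For $x\in\{0,\dots,N\}$ and $a\in A$
form the edge
$$
E(x,a)=\{(j,\,x+2^ja):1\le j\le r\}.
$$
This gives $(N+1)|A|$ distinct edges on $O(N)$ vertices. Suppose that edges
$E(x_i,a_i)$ and vertices $v_i=(j_i,y_i)$ form a cycle of length $l\le4$.
Distinct vertices of an edge have different first coordinates, so
$j_i\ne j_{i+1}$. Distinct edges with the same $a$ are disjoint, so
$a_i\ne a_{i+1}$. Summing $y_{i+1}-y_i$ around the cycle gives
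$$
\sum_{i=1}^l(2^{j_{i+1}}-2^{j_i})a_i=0.
$$
The coefficients are nonzero and have sum zero. Since $A$ is $(4,B)$-free,
the solution is trivial, and so every value among the $a_i$ occurs at least
twice. This forces $l=4$, $a_1=a_3$, $a_2=a_4$ and
$$
2^{j_2}+2^{j_4}=2^{j_1}+2^{j_3}.
$$
A sum of two powers of two determines its summands. Hence
$j_2\in\{j_1,j_3\}$, a contradiction. Rescaling $N$ by a constant factor and
adding isolated vertices gives the lower bound.

For the upper bound, select one pair of vertices from each edge. The girth
condition implies that these pairs are distinct and form a graph without
cycles of length four. Such a graph has $O(N^{3/2})$ edges \cite{kov54}.
\end{IEEEproof}

\subsection{Discussion}
Our bounds determine exponents, but not orders of magnitude. The use of
spheres costs a factor $e^{O(\sqrt{\ln n})}$, and we do not know whether
$A_q(n,5)=\Theta(q^n/n^2)$ for every fixed $q$. For the same reason,
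Theorem~\ref{thm:applications} does not prove the conjecture of \cite{laz03}
that $k$-fold Sidon sets of size proportional to $\sqrt N$ exist. Our checks
are computed in a characteristic that grows with $n$, so the results give no
new bound for linear codes over $\ff_q$.

The argument of Section~\ref{sec:fixed} relies on the finiteness in
Lemma~\ref{lem:ratios}. If one more power sum is dropped, the normalized
solutions in general form curves, and Lemma~\ref{lem:avoid} no longer
applies.

\section{Conclusion}
We proved that the least redundancy of a $q$-ary double-error-correcting
code is $(2+o(1))\log_qn$ for every alphabet size $q$. We also showed that
$\rho(q,6)\le17/6$ and that $\rho(q,d)\le d-3$ for all $d\ge4$, and we found
the growth exponents of $k$-fold Sidon sets and of uniform hypergraphs of
girth five. Whether $\rho(q,d)=\floor{(d-1)/2}$ for all alphabets when
$d\ge6$ is left open.

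\end{document}
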